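# Cheeger's differentiation theorem: a qualitative criterion and an optimal dimension bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We weaken the hypothesis and strengthen the conclusion of the differentiation theorem of Bate, Kangasniemi and Orponen. A metric measure space is a Lipschitz differentiability space as soon as $\operatorname{Lip}f$ vanishes almost everywhere on the zero set of every $*$-upper gradient of $f$. If the measure has doubling exponent $s$, every chart has dimension at most $\max\{\dim_N X,s-1\}$, where $\dim_N$ is the Assouad–Nagata dimension. This bound is optimal. For every $n\ge2$ and $Q>n+1$ we construct an Ahlfors $Q$-regular space with a $(1,1)$-Poincaré inequality, Nagata dimension $1$ and analytic dimension $n$. This answers a question of Kleiner and Schioppa.

## 1. Introduction

A *metric measure space* $(X,d,\mu)$ is a complete separable metric space with a $\sigma$-finite Borel measure. Write
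$$\operatorname{Lip}(f,x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)}.$$
A *chart of dimension $n$* consists of a Borel set $U$ of positive measure and a Lipschitz map $\varphi:X\to\mathbb R^n$ with the following property: for every Lipschitz $f:X\to\mathbb R$ and a.e. $x\in U$, there is a unique $\lambda\in\mathbb R^n$ with $\operatorname{Lip}(f-\lambda\cdot\varphi,x)=0$. If countably many charts cover almost all of $X$, then $X$ is a *Lipschitz differentiability space* (LDS). The supremum of the chart dimensions is the *analytic dimension* $\dim_{\rm an}X$. Cheeger [Ch] proved that every PI space, that is, every doubling space with a Poincaré inequality, is an LDS.

A Borel function $\rho\ge0$ is a *$*$-upper gradient* of $f$ if $|(f\circ\gamma)'|\le(\rho\circ\gamma)|\gamma'|$ a.e. for every bi-Lipschitz map $\gamma$ from a compact subset of $\mathbb R$ to $X$. Every $*$-upper gradient is an upper gradient. There is an a.e. minimal one, denoted $|Df|_*$ [BES].

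The *Nagata dimension* $\dim_NX$ is the least $m$ for which there is a constant $C$ with the following property. For every $r>0$, $X$ is covered by $m+1$ families of sets of diameter at most $Cr$, and distinct sets in the same family are at least $r$ apart.

### Previous results

Bate, Kangasniemi and Orponen [BKO, Theorems 1.4 and 6.2] proved the following. Suppose that $\dim_HX<\infty$ and that $\operatorname{Lip}f\le C\rho$ a.e. for all Lipschitz $f$ and all $*$-upper gradients $\rho$ of $f$. Then $X$ is an LDS and $\dim_{\rm an}X\le\dim_HX$.

Bate, Eriksson-Bique and Soultanis [BES, Theorem 1.7] removed the dimension assumption. They showed that being an LDS is equivalent to the identity $\operatorname{Lip}f=|Df|_*$. It is also equivalent to an inequality $\operatorname{Lip}(f,x)\le\omega_x(|Df|_*(x))$, with moduli of continuity $\omega_x$ independent of $f$.

The Hausdorff dimension bound also follows from [DMR]. David [D, Theorem 7.6] bounded the analytic dimension by the Lipschitz dimension, and highlighted the question of whether the smaller Nagata dimension is a bound. Kleiner and Schioppa [KS] constructed PI spaces of analytic dimension $1$ and Nagata dimension $n$. They asked whether, for $n\ge2$, there is a PI space of analytic dimension $n$ and Nagata dimension $1$ [KS, Question 1.2]. To my knowledge these questions have remained open.

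### New results

**Theorem A.** *A metric measure space is an LDS if and only if it satisfies:*

**(Z)** *For every Lipschitz $f$ and every $*$-upper gradient $\rho$ of $f$, we have $\operatorname{Lip}f=0$ a.e. on $\{\rho=0\}$.*

Thus no inequality, and no uniformity in $f$, has to be assumed.

**Theorem B.** *Suppose that $X$ satisfies (Z) and that, for some constants $C$ and $s$,*
$$0<\mu(B(x,R))\le C(R/r)^s\mu(B(x,r))<\infty\qquad(x\in X,\ 0<r\le R).\tag{1.1}$$
*Then*
$$\dim_{\rm an}X\le\min\big\{\dim_HX,\ \max\{\dim_NX,\,s-1\}\big\}.$$

For an Ahlfors $Q$-regular space one can take $s=Q=\dim_HX$. The bound of [BKO] then improves by a full unit whenever $\dim_NX\le Q-1$.

**Theorem C.** *For every integer $n\ge2$ and every real $Q>n+1$, there is a compact Ahlfors $Q$-regular space $X$ with a $(1,1)$-Poincaré inequality such that $\dim_NX=1$ and $X$ is covered by one chart of dimension $n$.*

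This answers the question of Kleiner and Schioppa for every $n$. It also shows that the Nagata dimension does not bound the analytic dimension. By Theorem B, no such space exists for $Q<n+1$. The borderline case $Q=n+1$ is not decided here.

**Corollary D.** *Let $Q>1$ be a non-integer and let $1\le m\le Q$ be an integer. The largest analytic dimension of an Ahlfors $Q$-regular LDS of Nagata dimension $m$ is exactly $\max\{m,\lfloor Q\rfloor-1\}$. It is attained by a PI space.*

The superposition argument in Section 2 follows the pattern of Bate's non-differentiability constructions [B]. Limits of graphs as a source of PI spaces go back to [La, CK]. Our construction also uses the pull-back of coverings, familiar from self-similar groups, and Whitney's patching of Taylor polynomials.

## 2. Proof of Theorem A

An LDS satisfies (Z) because $\operatorname{Lip}f=|Df|_*$ a.e. For the converse, assume (Z) and suppose that $X$ is not an LDS. Both properties depend only on the null sets, so we may assume $\mu(X)=1$.

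If $K$ is closed and non-empty, then $1_{X\setminus K}$ is a $*$-upper gradient of $\operatorname{dist}(\cdot,K)$. Hence
$$\operatorname{Lip}(\operatorname{dist}(\cdot,K),x)=0\quad\text{for a.e. }x\in K.\tag{2.1}$$
In other words, porous sets are null. This implies that $\limsup_{r\to0}\mu(B(x,2r))/\mu(B(x,r))<\infty$ a.e. ([MMPZ, Theorem 3.6]; see also [BS]). So the sets
$$E_k=\{x:\mu(B(x,r))\ge r^k\text{ for }0<r<1/k\}$$
cover almost all of $X$. A packing argument gives $\dim_HE_k\le k$. For some $k$, the space $(X,d,\mu|_{E_k})$ is not an LDS.

By [BKO, Proposition 2.1], there is then a Lipschitz $\varphi:X\to\mathbb R^{k+1}$ such that, on a subset of $E_k$ of positive measure, $\operatorname{Lip}(w\cdot\varphi,x)>0$ for all unit vectors $w$. After cutting off and rescaling, we obtain a $1$-Lipschitz $\varphi$ with bounded support, a compact $S\subset E_k$ with $\mu(S)>0$, and $\delta\in(0,1)$ such that
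$$\operatorname{Lip}(w\cdot\varphi,x)>\delta\qquad(x\in S,\ |w|=1).$$

We use two further results.

* For each $\theta>0$, almost all of $S$ is a finite disjoint union of Borel sets $S_l$, on each of which $|D(w_l\cdot\varphi)|_*\le\theta$ a.e. for some unit vector $w_l$. Since $\dim_HS<k+1$, this follows from [BKO, Theorems 4.5 and 5.3 and Lemma 4.2], as in the proof of [BKO, Proposition 6.3].
* Every $1$-Lipschitz $f$ with bounded support is the limit, uniformly on compact sets, of $1$-Lipschitz functions $f_j$ with $\operatorname{Lip}_af_j\to|Df|_*$ a.e. [BES, Theorem 1.5]. Here $\operatorname{Lip}_ag(x)$ is the limit as $r\to0$ of the Lipschitz constant of $g|_{B(x,r)}$.

**Lemma 2.1.** *Let $0<\varepsilon<1$. For every sufficiently small $R>0$ there are $r\in(0,R)$, a compact $K\subset S$ with $\mu(S\setminus K)<\varepsilon$, and a function $h:X\to[-\varepsilon R,\varepsilon R]$ such that, for every $x\in K$:*

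1. *$h$ is constant on $B(x,r)$, and $|h(y)-h(x)|\le6d(x,y)$ for all $y\in X$;*
2. *$|h(y)-h(x)|>\delta d(x,y)/2$ for some $y\in B(x,R)$.*

*Proof.* Put $\theta=\min\{\delta,\varepsilon\}/8$. Choose compact sets $K_l\subset S_l$ with negligible loss of measure. Let $R$ be less than a third of their mutual distances, and put $\eta=\varepsilon R/10$. Below, *shrinking* $K_l$ means passing to a compact subset with arbitrarily small loss of measure.

Fix $l$ and let $f=w_l\cdot\varphi$. After shrinking, there is a $1$-Lipschitz $g$ with $|g-f|\le\eta$ and $\operatorname{Lip}_ag<2\theta$ on $K_l$. Then $\operatorname{Lip}(f-g)>\delta/2$ on $K_l$. By compactness, there are a finite set $Y$ and $\tau_0\in(0,\eta)$ such that every $x\in K_l$ has some $y\in Y\cap B(x,\eta)$ with
$$|(f-g)(y)-(f-g)(x)|>\delta d(x,y)/2+3\tau_0.\tag{2.2}$$

Shrinking again, choose a $1$-Lipschitz $g'$ with $|g'-f|\le\tau_0$ on $K_l\cup Y$ and $\operatorname{Lip}_ag'<2\theta$ on $K_l$. The function $u=g'-g$ is $2$-Lipschitz, and $|u|\le2\eta$ on $K_l$. By compactness, there is $\tau\in(0,\tau_0)$ such that $|u(y)-u(x)|\le4\theta d(x,y)$ whenever $x\in K_l$ and $d(x,y)<\tau$.

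By averaging over $a\in[0,\tau]$, choose $a$ so that the set
$$\{x\in K_l:\operatorname{dist}(u(x),a+\tau\mathbb Z)<\theta\tau\}$$
has measure at most $2\theta\mu(K_l)$. Remove this set from $K_l$. Let $\hat u$ be $u$ rounded down to $a+\tau\mathbb Z$.

For $x\in K_l$, the function $\hat u$ is constant on $B(x,\tau/4)$. Outside that ball,
$$|\hat u(y)-\hat u(x)|\le2d(x,y)+\tau\le6d(x,y).$$
The point $y$ in (2.2) satisfies property 2 for $\hat u$. Also $|\hat u|\le5\eta$ within distance $\eta$ of $K_l$.

On the $R$-neighbourhood of each $K_l$, let $h$ be the corresponding $\hat u$ truncated to $[-\varepsilon R,\varepsilon R]$. Put $h=0$ elsewhere. Take $K=\bigcup K_l$, and let $r$ be the least of the numbers $\tau/4$. If $x\in K$ and $d(x,y)\ge R$, then $|h(y)-h(x)|\le2d(x,y)$, so both properties hold. ∎

Let $\varepsilon_0=\min\{\delta/8,\mu(S)/2\}$. For $j\ge1$, apply the lemma with $\varepsilon=2^{-j}\varepsilon_0$ to get $h_j,K^j,r_j,R_j$, choosing $R_{j+1}\le r_j/2$. Put $K=\bigcap K^j$ and $F=\sum h_j$. Then $\mu(K)>0$.

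Let $x\in K$ and $R_{j+1}\le d(x,y)<R_j$, where $R_0=\infty$. The terms of index less than $j$ do not contribute to $F(y)-F(x)$. Those of index greater than $j$ contribute at most $2\varepsilon_0R_{j+1}\le\delta d(x,y)/4$. Therefore
$$|F(y)-F(x)|\le7d(x,y),\qquad\operatorname{Lip}(F,x)\ge\delta/4\qquad(x\in K,\ y\in X).$$
The first bound also holds for the partial sums.

Let $\tilde F$ be a $7$-Lipschitz extension of $F|_K$ to $X$. Since $|\tilde F-F|\le14\operatorname{dist}(\cdot,K)$, (2.1) gives $\operatorname{Lip}\tilde F\ge\delta/4$ a.e. on $K$.

On the other hand, the partial sums are locally constant on $K$. Given a fragment $\gamma$, compose them with $\gamma$ on $D=\gamma^{-1}(K)$ and extend affinely across the gaps of $D$. The resulting functions are uniformly Lipschitz, converge uniformly, and have derivative zero a.e. on $D$. Their derivatives converge weak-$*$, so $(\tilde F\circ\gamma)'=0$ a.e. on $D$. Thus $7\cdot1_{X\setminus K}$ is a $*$-upper gradient of $\tilde F$. This contradicts (Z). ∎

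## 3. Proof of Theorem B

By Theorem A, $X$ is an LDS, so the Hausdorff dimension bound holds. Suppose that there is a chart of dimension $n\ge1$ with $n>s-1$. We must show that $\dim_NX\ge n$.

We use the blow-up theorem of Cheeger, Kleiner and Schioppa [CKS, Theorem 1.11]. At a.e. point of the chart there is a measured tangent $(Y,\nu,y_0)$ with a Lipschitz map $\varphi:Y\to\mathbb R^n$, $\varphi(y_0)=0$, such that for each $i\le n$,
$$\nu=\int\gamma_*\mathcal L^1\,d\mathbb P_i(\gamma).\tag{3.1}$$
Here, after a linear reparametrisation, $\mathbb P_i$ is a measure on $L$-Lipschitz curves $\gamma:\mathbb R\to Y$ with $(\varphi\circ\gamma)'\equiv e_i$.

The space $Y$ is proper and $\nu$ inherits (1.1). Its topological dimension satisfies $\dim Y\le\dim_NY\le\dim_NX$ [LS, LR]. It therefore suffices to prove that $\dim Y\ge n$.

**Step 1: the fibres of $\varphi$ contain no non-trivial continuum.** Let $A$ be a box whose $i$-th side has length $\rho$. A curve in (3.1) spends time at most $\rho$ in $\varphi^{-1}(A)$. Following it for one unit of time after a visit to $B(y_0,R)\cap\varphi^{-1}(A)$, we get
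$$\nu\big(B(y_0,R)\cap\varphi^{-1}(A)\big)\le\rho\,\nu\big(B(y_0,R+L)\cap\varphi^{-1}(A+[0,1]e_i)\big).$$
Apply this successively for $i=1,\dots,n$. For a cube $A$ of side $\rho$, the left side is then at most $\rho^n\nu(B(y_0,R+nL))$.

A non-trivial continuum in a fibre would contain the centres of at least $c/\rho$ disjoint balls of radius $\rho$. Each ball has measure at least $c\rho^s$, and all of them map into one cube of side $C\rho$. Thus $\rho^{s-1}\le C\rho^n$ for small $\rho$, which is false.

An *$\eta$-chain* is a finite sequence with consecutive distances less than $\eta$. Hausdorff limits of $\eta$-chains in a compact set, as $\eta\to0$, are connected. So Step 1 implies:

**(3.2)** For compact $Z\subset Y$ and $\varepsilon>0$, the following holds for all small $\eta$. Every $\eta$-chain in $Z$ whose $\varphi$-image has diameter at most $3\eta$ has diameter less than $\varepsilon$.

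**Step 2: masses of pieces.** Let $O\subset\mathbb R^n$ be open and convex. A *piece over $O$* is a bounded set $P$ that is relatively open and closed in $\varphi^{-1}(O)$.

For $\zeta\in C_c^\infty(O)$, the function $1_P\,\zeta\circ\varphi$ is $C^1$ and compactly supported along each curve in (3.1). Integrating its derivative gives $\int_P(\partial_i\zeta)\circ\varphi\,d\nu=0$ for each $i$. Hence there is a constant $m(P)$ with
$$\varphi_*(\nu|_P)=m(P)\,\mathcal L^n|_O.$$

Let $O=B(0,\eta_0)$, and let $W$ be the $\eta_0$-chain component of $y_0$ in $\varphi^{-1}(O)$. By (3.2) with $Z=\overline B(y_0,2)$, we have $W\subset B(y_0,1)$ for small $\eta_0$. So $W$ is a piece. It is open and non-empty, so $m(W)>0$.

**Step 3: a relative cycle.** Fix an $n$-simplex $\Delta\subset O$ containing a ball $B(0,3a)$. Triangulate $\Delta$ with mesh less than $\eta$, where $\eta$ is small. For each closed face $\sigma$, let $O_\sigma\subset O$ be its open $\eta$-neighbourhood. Let $\mathcal P(\sigma)$ be the finite set of $\eta$-chain components of $W\cap\varphi^{-1}(O_\sigma)$. These are pieces over $O_\sigma$, and by (3.2) their diameters tend to $0$ uniformly as $\eta\to0$.

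If $\sigma\subset\sigma'$, each $P\in\mathcal P(\sigma)$ lies in a unique $P'\in\mathcal P(\sigma')$. By Step 2,
$$m(P')=\sum_{P\in\mathcal P(\sigma),\ P\subset P'}m(P).\tag{3.3}$$
Consider the abstract real simplicial chain
$$c=\sum\operatorname{sgn}(\sigma_0,\dots,\sigma_n)\,m(P_0)\,[(\sigma_0,P_0),\dots,(\sigma_n,P_n)].$$
The sum is over flags $\sigma_0\subset\dots\subset\sigma_n$ with $\dim\sigma_i=i$, and over $P_0\subset\dots\subset P_n$ with $P_i\in\mathcal P(\sigma_i)$. The sign is the orientation of the simplex of barycentres.

In $\partial c$, faces omitting an index $0<i<n$ cancel, because the two choices of $\sigma_i$ have opposite signs. Faces omitting the index $0$ cancel by (3.3), because the two vertices of $\sigma_1$ contribute $m(P_1)$ with opposite signs. Faces omitting the index $n$ cancel unless $\sigma_{n-1}\subset\partial\Delta$.

Let $\pi$ be the simplicial map sending $(\sigma,P)$ to the barycentre of $\sigma$. Then $\pi$ maps the support of $\partial c$ into $\partial\Delta$, and $\pi_*c=m(W)[\Delta]$.

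**Step 4: conclusion.** Suppose that $\dim Y\le n-1$. Take a fine finite open cover of $\overline W$ of multiplicity at most $n$. A partition of unity gives a continuous $F:\overline W\to\mathbb R^n$ with $|F-\varphi|<a$, whose image lies in finitely many simplices of dimension at most $n-1$. Choose $b\in B(0,a)\setminus F(\overline W)$.

Define $\hat F(\sigma,P)=F(y_P)$ for some $y_P\in P$, and extend affinely over simplices. For small $\eta$, uniform continuity of $F$ shows that $\hat F$ omits $b$. Also $|\hat F-\pi|<2a$. So on the support of $\partial c$, the straight homotopy from $\hat F$ to $\pi$ omits $b$.

Hence $m(W)[\partial\Delta]$ is homologous to $\partial\hat F_*c$ in $\mathbb R^n\setminus\{b\}$. This is impossible, because $[\partial\Delta]\ne0$ in $\tilde H_{n-1}(\mathbb R^n\setminus\{b\};\mathbb R)$. ∎

## 4. A template for the construction

The rest of the paper proves Theorem C and Corollary D. Fix $n\ge2$. From now on $|\cdot|$ is the maximum norm on $\mathbb R^n$. **The constants $C$, $c$ and those implicit in $O(\cdot)$ depend only on $n$.**

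An *$n$-graph* is a set $V$ with permutations $a_1,\dots,a_n$, which need not commute. Its realisation $\Gamma(V)$ has an oriented unit edge from $v$ to $a_iv$ for each $v$ and $i$. Write
$$\nabla_ig=g\circ a_i-g,\qquad|\nabla g|=\sum_i|\nabla_ig|.$$
Let $G=\Gamma(\mathbb Z^n)$ be the standard grid.

The template is an $n$-graph lying over a fine lattice in $\mathbb R^n$. Each vertex has a nearby position in the one-dimensional set $G$, and these positions have small second differences.

**Proposition 4.1.** *Let $M\ge C$ be an integer, let $N\ge M$ be a perfect square, and put $\Lambda=M^{-1}\mathbb Z^n$. There are an $n$-graph structure on $\tilde A=\Lambda\times\{1,\dots,N\}$ and a map $t:\tilde A\to G$, both $\mathbb Z^n$-equivariant, with the following properties. Write $x(\alpha)$ for the $\Lambda$-coordinate of $\alpha$, and put $h_z(\alpha)=(1-d_G(t(\alpha),z))_+$ for $z\in\mathbb Z^n$.*

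* **(T1)** $x(a_i\alpha)=x(\alpha)+e_i/M$.
* **(T2)** *If $h_z(\alpha)>0$, then $|x(\alpha)-z|\le2/3$.*
* **(T3)** $d_G(t(\alpha),t(a_i\alpha))\le C/M$ *and* $|\nabla_i\nabla_jh_z|\le C(M^{-2}+N^{-1})$.
* **(T4)** *For every $f:\tilde A\to\mathbb R$, with $\bar f(x)=N^{-1}\sum_sf(x,s)$,*
$$\sum_{|x|\le1/5}\sum_s|f(x,s)-\bar f(x)|\le C\sum_{|x|\le1/4}\sum_s|\nabla f|(x,s).$$

*Proof.* All choices are made $\mathbb Z^n$-equivariantly. We call the $N$ vertices over $x$ *slots*. They will be divided among *tanks*, located at points of $\mathbb Z^n$, and *pipes*, which carry slots between tanks.

**Masses and fluxes.** Fix a smooth $\beta\ge0$ on $\mathbb R$, positive exactly on $(-0.6,0.6)$, whose integer translates sum to $1$. Put $\delta=1/100$. For $w\in\mathbb Z^n$ and $u\in\delta\mathbb Z^n$ define the partitions of unity
$$b_w(x)=\prod_i\beta(x_i-w_i),\qquad\lambda_u(x)=\prod_i\beta\big((x_i-u_i)/\delta\big).$$
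For $x\in\Lambda$, round each $Nb_w(x)$ up or down to an integer $m_w(x)$, keeping $\sum_wm_w(x)=N$.

Let $x'=x+e_i/M$. The finitely supported matrix $\lambda_u(x)(m_w(x')-m_w(x))$ has integer row and column sums. By the integrality theorem for network flows, each entry can be replaced by its floor or ceiling without changing these sums. This gives integers $F^i_{u,w}(x)$ with
$$\sum_wF^i_{u,w}(x)=0,\qquad\sum_uF^i_{u,w}(x)=m_w(x')-m_w(x),\tag{4.1}$$
$$F^i_{u,w}(x)=N\lambda_u(x)\big(b_w(x')-b_w(x)\big)+O(1).\tag{4.2}$$
If $F^i_{u,w}(x)\ne0$, then $|x-u|<\delta$ and $|u-w|\le0.62$.

**Tanks and pipes.** Define $o(u)\in\mathbb Z^n$ by $o(u)_i=\lfloor u_i+1/2\rfloor$. A *pipe* is a pair $(u,w)$ with $|u-w|\le0.62$ and $w\ne o(u)$. Its *home* is $o(u)$. It is *present* at $x$ if $|x-u|\le4\delta$.

At most $C$ pipes are present at any $x$. The home $z$ of a present pipe satisfies $|x-z|\le0.54$, so $m_z(x)\ge cN$. We can therefore fix a small $\kappa=\kappa(n)>0$, put $P=\lfloor\kappa N\rfloor$, and allocate the $N$ slots over $x$ as follows:

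* each present pipe receives $P$ slots, numbered $1,\dots,P$;
* tank $z$ receives $m_z(x)-P\cdot\#\{\text{present pipes with home }z\}\ge0$ slots.

By (4.2), $F^i_{u,w}(x)/P=O(1/M)$.

**The permutations.** We define a bijection $a_i$ from the slots over $x$ to those over $x'$. Suppose that the pipe $(u,w)$ is present at both points, and write $F=F^i_{u,w}(x)$. Send its slot $s$ to its slot $s+F$ whenever both numbers lie in $[1,P]$. These are the *pipe edges*.

Assign every remaining slot over $x$ or $x'$ to a point of $\mathbb Z^n$:

* slots of tank $z$ are assigned to $z$;
* slots of a pipe present at only one of $x,x'$ are assigned to its home;
* the $|F|$ unmatched slots at the low end of a pipe $(u,w)$ are assigned to $o(u)$, and the $|F|$ unmatched slots at its high end are assigned to $w$.

Count the slots assigned to $z$ over $x'$, and subtract the number over $x$. The first two rules contribute $m_z(x')-m_z(x)$. Under the third rule, a pipe contributes $F$ at its home and $-F$ at $w$. The total is therefore
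$$m_z(x')-m_z(x)+\sum_{u:\,o(u)=z}\sum_wF^i_{u,w}(x)-\sum_uF^i_{u,z}(x),$$
where the terms with $w=o(u)=z$ cancel. By (4.1), this total is $0$.

So we can complete $a_i$ by matching arbitrarily the slots assigned to the same $z$. Call the resulting edges *free edges at $z$*. Property (T1) holds.

**Positions.** For each pipe, choose a Lipschitz path $\gamma_{u,w}:\mathbb R\to G$ along a shortest route from $o(u)$ to $w$. Take it equal to $o(u)$ on $(-\infty,1/4]$ and to $w$ on $[3/4,\infty)$. Let it move smoothly along edges and pause at every vertex, so that each function $(1-d_G(\gamma_{u,w}(\cdot),z))_+$ is smooth.

Choose a smooth $\chi_u:\mathbb R^n\to[0,1]$ equal to $1$ for $|x-u|\le2\delta$ and to $0$ for $|x-u|\ge3\delta$. Up to translation there are finitely many such paths and cut-offs, and they do not depend on $M$ or $N$.

Define $t=z$ on the slots of tank $z$. On slot $s$ of the pipe $(u,w)$ over $x$, define
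$$t=\gamma_{u,w}\big(\chi_u(x)\,s/P\big).$$
A non-empty tank is within $0.6$ of $x$. Both ends of a present pipe are within $0.66$ of $x$, and hence so are all vertices on its route. This proves (T2).

**Proof of (T3).** An endpoint of a free edge at $z$ is of one of four kinds:

* a slot of tank $z$;
* a slot of a pipe with home $z$, with $|x-u|\ge4\delta-1/M$;
* a slot of a pipe with home $z$, with $s/P=O(1/M)$;
* a slot of a pipe $(u,z)$, with $s/P=1-O(1/M)$ and $|x-u|\le\delta+1/M$.

In each case the position is $z$, and for large $M$ it is still $z$ after at most three pipe edges. Any further free edge met on the way is therefore also at $z$. So $t$ is constant on every path of at most three edges that contains a free edge.

In particular, $t$ does not change along a free edge. Along a pipe edge it moves by $O(1/M)$. This proves the first bound.

The quantity $\nabla_i\nabla_jh_z(\alpha)$ involves the path $a_j\alpha,\ \alpha,\ a_i\alpha,\ a_ja_i\alpha$. It vanishes if this path contains a free edge. Otherwise the path lies in one pipe, where $h_z$ is a function of $\zeta=(x,s/P)$ with bounded $C^2$ norm. The four points are $\zeta+B$, $\zeta$, $\zeta+A$ and $\zeta+A+B'$. By (4.2),
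$$A,B,B'=O(1/M),\qquad B'-B=O(M^{-2}+N^{-1}).$$
Taylor's formula gives the second bound.

**Proof of (T4).** Since $N$ is a square, the Margulis–Gabber–Galil expanders [HLW, Theorem 8.2] give four permutations $\pi_1,\dots,\pi_4$ of $\{1,\dots,N\}$ whose graph has edge expansion bounded below by an absolute constant. Applying this to level sets gives, for every function $g$ with mean $\bar g$,
$$\sum_s|g(s)-\bar g|\le C\sum_{l=1}^4\sum_s|g(\pi_ls)-g(s)|.\tag{4.3}$$

Put $\pi_0=\mathrm{id}$. Over $|x|\le0.3$ no pipe is present, and all slots belong to tank $0$. So we may prescribe the edges within this region. Let $a_i$ preserve $s$ for $i\ne2$. Let $a_2$ act on $s$ by $\pi_l$, where $l\equiv Mx_1\pmod5$.

To go from $(x,s)$ to $(x,\pi_ls)$, move in direction $e_1$ to a column with residue $l$ and apply $a_2$. Then move to a column with residue $0$, apply $a_2^{-1}$, and return to $x$. This takes at most $18$ steps. Each edge lies on at most $C$ of these paths, so (4.3) implies (T4). ∎

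## 5. The space

### Substitution

Put $A=\tilde A/\mathbb Z^n$, a set of $M^nN$ *letters*. For a finite $n$-graph $V$, the realisation $\Gamma(V)$ covers the bouquet $G/\mathbb Z^n$. Define
$$V'=\{(\alpha,\tau)\in A\times\Gamma(V):\ \tau\text{ lies over }t(\alpha)\}.$$
Set $a_i(\alpha,\tau)=(a_i\alpha,\tau')$, where $\tau'$ is obtained by lifting, from $\tau$, the short geodesic between $t(\alpha)$ and $t(a_i\alpha)$. Lifting is reversible, so $V'$ is an $n$-graph.

Call $\tau$ the *position* of $p=(\alpha,\tau)$. The *parent* of $p$ is the vertex nearest to $\tau$, with midpoints rounded to the initial vertex of their edge. Each vertex of $V$ has exactly one child with each letter.

For $\alpha\in\tilde A$, round $t(\alpha)$ in the same way to $z(\alpha)\in\mathbb Z^n$. Put $\xi(p)=x(\alpha)-z(\alpha)\in\Lambda$. This depends only on the letter of $p$, and $|\xi|\le2/3$ by (T2).

**The local model at $p$.** Let $v$ be the parent of $p$, and represent the letter of $p$ by $\alpha\in\tilde A$ with $z(\alpha)=0$. Lift the union of the $2n$ edges of $G$ at $0$ to $\Gamma(V)$, by a map $t\mapsto\hat t$ with $\hat0=v$.

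If $\alpha'$ is within $cM$ steps of $\alpha$, then $t(\alpha')$ is within $1/10$ of $t(\alpha)$, and so lies in this union. On such $\alpha'$, the map $\alpha'\mapsto p'=(\alpha',\widehat{t(\alpha')})$ commutes with the $a_i$. In particular:

**(5.1)** Vertices of $V'$ at distance at most $cM$ have positions within $1/10$ of each other, and their parents are equal or adjacent.

### Extending functions

For $g:V\to\mathbb R$, define $Eg:V'\to\mathbb R$ in the local model by
$$Eg(p)=\sum_zh_z(\alpha)J_z(x(\alpha)),\qquad J_z(x)=g(\hat z)+\sum_i\nabla_ig(\hat z)\,(x_i-z_i).\tag{5.2}$$
Only the endpoints of the edge containing the position contribute. Hence the same formula, with the same $J_z$, holds at every $p'$ in the local model.

Put $L_1(g)=\max_i\|\nabla_ig\|_\infty$ and $L_2(g)=\max_{i,j}\|\nabla_i\nabla_jg\|_\infty$. Note that $L_2(g)\le2L_1(g)$.

**Lemma 5.1.** *If $v$ is the parent of $p$, then $|Eg(p)-g(v)|\le CL_1(g)$. Moreover,*
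$$M\,L_1(Eg)\le L_1(g)+CL_2(g),\qquad M\,L_2(Eg)\le C\Big(\frac1M+\frac MN\Big)L_2(g).$$

*Proof.* The first bound is immediate from (5.2). Since $\sum_zh_z=1$, in the local model we have
$$Eg=J_0(x)+\sum_{z=\pm e_l}h_z\,R_z(x),\qquad R_z=J_z-J_0.$$
The affine function $R_z$ has slope $O(L_2(g))$. Also $R_{e_l}(e_l)=0$ and $R_{-e_l}(0)=0$. So $R_z=O(L_2(g))$ on the region concerned.

By (T1), $\nabla_iJ_0=\nabla_ig(v)/M$ and $\nabla_iR_z=O(L_2(g)/M)$. Second differences of affine functions of $x$ vanish. The discrete product rule and (T3) now give
$$\nabla_i(h_zR_z)=O(L_2(g)/M),\qquad\nabla_i\nabla_j(h_zR_z)=O\big((M^{-2}+N^{-1})L_2(g)\big).$$
The two remaining bounds follow. ∎

### The limit

Fix $Q>n+1$. Take $M$ large in terms of $n$ and $Q$, and write $r_k=M^{-k}$. Put $m=\lfloor M^{(Q-n)/2}\rfloor$. Choose $N_k\in\{m^2,(m+1)^2\}$ successively so that
$$\tfrac14\le N_1\cdots N_k\,M^{-k(Q-n)}\le4.$$
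Since $Q-n>1$, for large $M$ we have $N_k\ge M$, and the factor $C(1/M+M/N_k)$ in Lemma 5.1 is at most $1/2$. This is the only use of the assumption $Q>n+1$.

Let $V_0$ be a point, and let $V_{k+1}=V_k'$, formed with the template for $N_{k+1}$. Then $\#V_k$ is within a factor $4$ of $r_k^{-Q}$. Let $d_k$ be the graph distance on $V_k$, allowed a priori to be infinite.

Let $\Sigma$ be the inverse limit of the $V_k$ under the parent maps, with the uniform probability measure $\mu$. For $p$ in $\Sigma$ or in $V_j$, write $p_k$ for its ancestor in $V_k$.

For $g:V_k\to\mathbb R$ and $j\ge k$, put $g_j=E^{j-k}g$. By Lemma 5.1, $M^{j-k}L_2(g_j)\le2^{k-j}L_2(g)$. Summing the estimates for $L_1$ gives the first inequality below. It follows that $\tilde g(p)=\lim_jg_j(p_j)$ exists on $\Sigma$ and satisfies the second:
$$L_1(g_j)\le CM^{k-j}L_1(g),\qquad|\tilde g(p)-g_j(p_j)|\le CM^{k-j}L_1(g).\tag{5.3}$$
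Applying this to truncations of $d_k(p_k,\cdot)$ gives
$$d_k(p_k,q_k)\le C\big(1+M^{k-j}d_j(p,q)\big)\qquad(p,q\in V_j,\ k\le j).\tag{5.4}$$

**Coordinates.** Define maps to the torus $\mathbb R^n/\mathbb Z^n$ by
$$\varphi_k(p)=\sum_{l<k}r_l\,\xi(p_{l+1})\quad(p\in V_k),\qquad\varphi(p)=\lim_k\varphi_k(p_k)\quad(p\in\Sigma).$$
Then $|\varphi(p)-\varphi_k(p_k)|\le r_k$, and
$$\varphi_k(a_ip)=\varphi_k(p)+r_ke_i.\tag{5.5}$$
Indeed, (5.5) is trivial for $k=0$. If it holds at level $k$, then $\varphi_{k+1}(p')=\varphi_k(v)+r_kx(\alpha')$ in each local model. Property (T1) then gives (5.5) at level $k+1$.

**Lemma 5.2.** *Let $p\in\Sigma$. Suppose that $\ell$ is constant, or that $k\ge1$ and $\ell$ is affine on the $1/10$-neighbourhood of $\varphi(p)$. If $g:V_k\to\mathbb R$ equals $\ell\circ\varphi_k$ within two steps of $p_k$, then $\tilde g(p)=\ell(\varphi(p))$.*

*Proof.* In the local model at $p_{k+1}$, every $J_z(x)$ equals $\ell(\varphi_k(p_k)+r_kx)$. So $Eg=\ell\circ\varphi_{k+1}$ within two steps of $p_{k+1}$. Iterate and pass to the limit. ∎

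**The metric.** Define a pseudometric on $\Sigma$ by
$$d(p,q)=\sup\{|\tilde g(p)-\tilde g(q)|:\ k\ge0,\ g:V_k\to[0,r_k]\}.$$
For every $j$,
$$d(p,q)\le Cr_j\big(1+d_j(p_j,q_j)\big),\qquad\text{and}\qquad d(p,q)<r_j\ \Rightarrow\ d_j(p_j,q_j)\le4.\tag{5.6}$$
For the first assertion, use (5.3) when $k\le j$, and use $|\tilde g|\le Cr_k$ when $k>j$. For the second, suppose that $d_j(p_j,q_j)\ge5$. Let $g$ equal $r_j$ within two steps of $p_j$ and $0$ elsewhere. Lemma 5.2 gives $\tilde g(p)=r_j$ and $\tilde g(q)=0$.

Let $X$ be the metric quotient of $(\Sigma,d)$, with the push-forward measure, still denoted $\mu$. By (5.6) the quotient map is continuous, so $X$ is compact.

A ball of radius $Cr_j$ contains a cylinder of level $j$. A ball of radius $r_j$ meets at most $C$ such cylinders. Hence **$X$ is Ahlfors $Q$-regular**. By (5.5) and (5.6), $\varphi$ descends to a Lipschitz map on $X$.

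**Proposition 5.3.** $\dim_NX\le1$.

*Proof.* Cover $\Gamma(V_k)$ by two families: the closed $1/4$-balls about the vertices, and the closed middle halves of the edges. Distinct sets in one family are at least $1/2$ apart.

Pull these sets back to $\Sigma$ using the position of $p_{k+1}$, and take their images in $X$. By (5.6), the resulting sets have diameter at most $Cr_k$. By (5.6) and (5.1), distinct sets in one family are at least $r_{k+1}$ apart. Since $r_k/r_{k+1}=M$ is fixed and $X$ is bounded, this gives the required covers at all scales. ∎

## 6. The Poincaré inequality

Fix $j$ and $f:V_j\to\mathbb R$. For $v\in V_k$ with $k\le j$, let $[v]\subset V_j$ be the set of its descendants. Let $w_k=\#[v]$, and let $f_v$ be the mean of $f$ on $[v]$. Put
$$\omega_k(v)=\sum_{p\in[v]}|f(p)-f_v|+w_k\sum_i|f_{a_iv}-f_v|.$$
In particular $\omega_j=|\nabla f|$. For $l\ge k$, write $B_l(v,D)=\{q\in V_l:d_k(q_k,v)\le D\}$.

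**Lemma 6.1.** *There are constants $C$ and $D$, depending only on $n$, such that for $k<j$ and $v\in V_k$,*
$$\omega_k(v)\le CM^{j-k}\sum_{B_j(v,D)}|\nabla f|+C\sum_{B_{k+1}(v,D)}\omega_{k+1}.\tag{6.1}$$

*Proof.* Call a quantity *controlled* if it is bounded by the right side of (6.1), for some $C$ and $D$ depending only on $n$. Put $T=M^{j-k}$, and for $p\in V_j$ put
$$y(p)=\sum_{l=k}^{j-1}M^{k-l}\xi(p_{l+1})\in T^{-1}\mathbb Z^n.$$
Then $|y(p)-\xi(p_{k+1})|\le1/M$, so $|y(p)|\le3/4$. Modulo $\mathbb Z^n$ we have $y(p)\equiv M^k\varphi_j(p)$. Hence
$$y(a_ip)\equiv y(p)+e_i/T\pmod{\mathbb Z^n}.\tag{6.2}$$

Let $Y=T^{-1}\mathbb Z^n\cap[-1/8,1/8]^n$, so that $\#Y\ge cT^n$. For $y\in Y$, the congruence $y(p)\equiv y$ forces $y(p)=y$. Define
$$Z(v,y)=\{p\in[v]:y(p)=y\},\qquad Z(v)=\bigcup_{y\in Y}Z(v,y).$$
The size of $Z(v,y)$ does not depend on $v$, because $y(p)$ depends only on letters. By (6.2), all residues of $y(p)$ are equally frequent in $V_j$. Thus $\#Z(v,y)=w_k/T^n$. Let $c(v,y)$ and $c_v$ be the means of $f$ on $Z(v,y)$ and $Z(v)$.

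**Step 1: transport.** For $b\in\mathbb Z^n$ with $|b|\le T$, let $\Phi_b=a_n^{b_n}\cdots a_1^{b_1}$. By (5.4), the corresponding path from $p\in[v]$ to $\Phi_bp$ stays in $B_j(v,C)$. Each initial segment of this word acts as a permutation. Therefore
$$\sum_{p\in[v]}|f(\Phi_bp)-f(p)|\le nT\sum_{B_j(v,C)}|\nabla f|.\tag{6.3}$$

We claim that, for $y,y'\in Y$,
$$\Phi_{T(y'-y)}Z(v,y)=Z(v,y'),\qquad a_i^TZ(v,y)=Z(a_iv,y).\tag{6.4}$$
Let $p^0,p^1,\dots$ be either of these paths, starting in $Z(v,y)$. Lift $y(p^l)$ modulo $\mathbb Z^n$ to a path $y^l$ in $\mathbb R^n$ that starts at $y$ and has steps of size $1/T$. It stays in $[0,1]e_i+[-1/8,1/8]^n$; in the first case any $i$ will do.

By (5.1), consecutive ancestors $p^l_{k+1}$ are equal or adjacent. Lift the letters along this path to a path $\alpha^l$ in $\tilde A$ with $z(\alpha^0)=0$. The difference $x(\alpha^l)-y^l$ is always within $1/M$ of $\mathbb Z^n$. It starts within $1/M$ of $0$ and changes by at most $2/M$ at each step. So it stays within $1/M$ of $0$.

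By (T2), every $t(\alpha^l)$ lies in the edge $[0,e_i]$. These points start at $0$. They end at $0$ in the first case and at $e_i$ in the second. The positions of the $p^l_{k+1}$ therefore stay in the lifted edge from $v$ to $a_iv$, and end at $v$ and $a_iv$ respectively. This proves the inclusions in (6.4). Equality follows by counting.

**Step 2: mixing.** The children of $v$ with $|\xi|\le0.3$ form a copy of the part of $\tilde A$ over $|x|\le0.3$. For such a child $(x,s)$, put $u(x,s)=f_{(x,s)}$. For $y\in Y$, let $x_y$ be a nearest point of $\Lambda$.

If $p\in Z(v,y)$ and $p_{k+1}=(x,s)$, then $|x|\le1/5$ and $|x-x_y|\le2/M$. Hence
$$|f(p)-\bar u(x_y)|\le|f(p)-u(x,s)|+|u(x,s)-\bar u(x)|+\max_{|x'-x|\le2/M}|\bar u(x)-\bar u(x')|.$$
Sum the right side over all descendants $p$ of all $(x,s)$ with $|x|\le1/5$. Each of the three sums is at most $C\sum_{B_{k+1}(v,0)}\omega_{k+1}$. For the first this holds by definition, and for the second by (T4). For the third, use
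$$N\,|\bar u(x+e_i/M)-\bar u(x)|\le\sum_s|\nabla_iu(x,s)|.$$
Replacing a constant by the mean costs at most a factor $2$. So $\sum_y\sum_{Z(v,y)}|f-c(v,y)|$ is controlled.

**Step 3: comparing means.** By (6.4),
$$\sum_y\#Z(v,y)\,|c(v,y)-c_v|\le\frac1{\#Y}\sum_{|b|\le T}\sum_{p\in[v]}|f(\Phi_bp)-f(p)|,$$
$$\#Z(v)\,|c_{a_iv}-c_v|\le\sum_{p\in[v]}|f(a_i^Tp)-f(p)|.$$
Combine these with (6.3), Step 2 and $\#Z(v)\ge cw_k$. It follows that $\sum_{Z(v)}|f-c_v|$ and $w_k|c_{a_iv}-c_v|$ are controlled.

The same holds at every $v'$ with $d_k(v,v')\le C$, after increasing $D$. Hence $\sum_{Z(v')}|f-c_v|$ is controlled for all such $v'$.

**Step 4: the remaining points.** Let $p\in[v]$. By (6.2), exactly $\#Y$ vectors $b\in\{0,\dots,T-1\}^n$ satisfy $\Phi_bp\in\bigcup_{v'}Z(v')$. The relevant $v'$ satisfy $d_k(v,v')\le C$. Since each $\Phi_b$ is injective,
$$\#Y\sum_{[v]}|f-c_v|\le\sum_b\sum_{p\in[v]}|f(\Phi_bp)-f(p)|+T^n\sum_{d_k(v,v')\le C}\ \sum_{Z(v')}|f-c_v|.$$
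Thus $\sum_{[v]}|f-c_v|$ is controlled, and so is $w_k|f_v-c_v|$. The same is true at each $a_iv$. Together with Step 3, this proves (6.1). ∎

We now iterate the lemma. Put $S_k=\{v\}$, and let $S_{l+1}$ consist of the children of the $D$-neighbourhood of $S_l$ in $V_l$. Take $M$ so large that $D+1\le cM$. By (5.1), the parent map sends the $(D+1)$-neighbourhood of $S_{l+1}$ into that of $S_l$. So all these neighbourhoods lie above $B_k(v,D+1)$.

Put $\Omega_l=M^{l-j}\sum_{S_l}\omega_l$ and $I=\sum_{B_j(v,D+1)}|\nabla f|$. Sum (6.1) over $S_l$. The overlap is at most $(2n+1)^D$, so
$$\Omega_l\le CI+\frac CM\,\Omega_{l+1},\qquad\Omega_j\le I.$$
Since $C$ does not depend on $M$, we may assume $C/M\le1/2$. Then
$$\omega_k(v)\le CM^{j-k}\sum_{B_j(v,D+1)}|\nabla f|.\tag{6.5}$$

**From now on $M$ is fixed, and constants may depend on it.** Let $f:X\to\mathbb R$ be Lipschitz. Write $\Sigma_v$ for the cylinder of $v$, and $f_v$ for the mean of $f$ on it. Apply (6.5) to the function $f^{(j)}(q)=f_q$ on $V_j$. By (5.6),
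$$r_j^{-1}|\nabla f^{(j)}|(p_j)\le Cr_j^{-1}\sup_{d(p,q)\le Cr_j}|f(q)-f(p)|.$$
The right side is uniformly bounded, and its upper limit as $j\to\infty$ is at most $C\operatorname{Lip}(f,p)$. Divide (6.5) by $\#V_j$ and use the reverse Fatou lemma:
$$\int_{\Sigma_v}|f-f_v|\,d\mu+\mu(\Sigma_v)\sum_i|f_{a_iv}-f_v|\le Cr_k\int_{\{q:\,d_k(q_k,v)\le D+1\}}\operatorname{Lip}f\,d\mu.$$

If $r_{k+1}<r\le r_k$, the ball $B=B(p,r)$ is covered by the cylinders within four steps of $p_k$. If $r>1$, take $k=0$. Summing the last inequality over these cylinders and using (5.6), we obtain
$$\int_B|f-f_B|\,d\mu\le Cr\int_{B(p,Cr)}\operatorname{Lip}f\,d\mu.$$
On a complete doubling space, this is equivalent to the $(1,1)$-Poincaré inequality for upper gradients [K, Theorem 2]. So **$X$ is a PI space**. In particular it is quasiconvex and contains an arc. With Proposition 5.3, this gives $\dim_NX=1$.

## 7. The analytic dimension

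Define the Lipschitz map $\psi:X\to\mathbb R^n$ by $\psi_i=\operatorname{dist}(\varphi_i,\mathbb Z)$. We show that $(X,\psi)$ is a chart.

By (5.5), $\varphi_k$ is equidistributed on $r_k\mathbb Z^n/\mathbb Z^n$. So $\varphi_*\mu$ is Lebesgue measure on the torus. Near a.e. point, $\psi$ therefore agrees with a local lift of $\varphi$, up to signs and additive constants.

**Uniqueness of derivatives.** Let $\lambda\ne0$, and choose $i$ with $|\lambda_i|=|\lambda|$. Given $p$ and a large $k$, choose $q$ with $q_k=a_i^{3n}p_k$. Then $d(p,q)\le Cr_k$, and
$$\varphi(q)-\varphi(p)=r_k(3n\,e_i+\theta)\quad\text{with }|\theta|\le2.$$
Thus $|\lambda\cdot(\varphi(q)-\varphi(p))|\ge nr_k|\lambda|$. So at a.e. $p$ we have $\operatorname{Lip}(\lambda\cdot\psi,p)>0$ for all $\lambda\ne0$.

**The functions $\tilde g$ are locally affine almost everywhere.** Let $g:V_k\to\mathbb R$. The letters of a random $p\in\Sigma$ are independent and uniform. So for a.e. $p$ there is $l\ge k$ with $|\xi(p_{l+1})|\le1/8$.

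By (T2), all vertices within six steps of $p_{l+1}$ have position $p_l$. On them, (5.2) reads $g_{l+1}=J_0(x)=\ell\circ\varphi_{l+1}$ for an affine function $\ell$. By (5.6) and Lemma 5.2, $\tilde g=\ell\circ\varphi$ on $B(p,r_{l+1})$.

**Existence of derivatives.** Let $f:X\to\mathbb R$ be $1$-Lipschitz. Define $g^k(v)=f_v$ on $V_k$, and put $f_k=\widetilde{g^k}$. By (5.6), $L_1(g^k)\le Cr_k$. By (5.3), $\|f_k-f\|_\infty\le Cr_k$.

The functions $f_k$ are uniformly Lipschitz on $X$. For $d(p,q)\ge r_k$, this follows from the last bound. If $d(p,q)<r_j$ with $j\ge k$, then (5.3) and (5.6) give $|f_k(p)-f_k(q)|\le Cr_j$, which handles all smaller distances.

Since $X$ is a PI space, it has a Cheeger differential $d$ with values in a cotangent bundle of finite rank. This differential is closable: if $u_k$ are Lipschitz, $u_k\to0$ in $L^2$ and $du_k\to\omega$ in $L^2$, then $\omega=0$ ([FHK]; see also [Ch, §4]).

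The sequence $df_k$ is bounded in $L^2$. By Mazur's lemma and closability, suitable convex combinations of the $df_k$ converge to $df$ in $L^2$. Each $df_k$ lies a.e. in the span of $d\psi_1,\dots,d\psi_n$, because $f_k$ is locally affine in $\psi$ near a.e. point. Hence so does $df$.

Thus for a.e. $p$ there is $\lambda$ with $\operatorname{Lip}(f-\lambda\cdot\psi,p)=0$. This completes the proof of Theorem C. ∎

**Proof of Corollary D.** The upper bound is Theorem B. For attainment, put
$$n=\max\{m,\lfloor Q\rfloor-1\},\qquad n'=n-m+1,\qquad Q'=Q-m+1>1.$$
If $n'\ge2$, then $Q'>n'+1$. Let $X'$ be the space given by Theorem C for $(n',Q')$. If $n'=1$, let $X'$ be Laakso's $Q'$-regular PI space [La]. It has Nagata dimension $1$, since its height function is Lipschitz light (see [D]).

The product $X'\times[0,1]^{m-1}$ is a $Q$-regular PI space. Its Nagata dimension is at most $m$, by the product inequality in [LS]. It is at least $m$, because the product contains a topological $m$-cube.

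Take the $n'$ coordinates of $X'$ (the height function, when $n'=1$) together with the $m-1$ Euclidean coordinates. At a.e. point, every non-trivial linear combination of them has positive pointwise Lipschitz constant. So the analytic dimension is at least $n$. ∎

## References

Theorem numbers for papers with an arXiv identifier refer to the arXiv versions.

[B] D. Bate, *Structure of measures in Lipschitz differentiability spaces*, J. Amer. Math. Soc. 28 (2015).

[BES] D. Bate, S. Eriksson-Bique, E. Soultanis, *Fragment-wise differentiable structures*, arXiv:2402.11284.

[BKO] D. Bate, I. Kangasniemi, T. Orponen, *Cheeger's differentiation theorem via the multilinear Kakeya inequality*, arXiv:1904.00808.

[BS] D. Bate, G. Speight, *Differentiability, porosity and doubling in metric measure spaces*, Proc. Amer. Math. Soc. 141 (2013).

[Ch] J. Cheeger, *Differentiability of Lipschitz functions on metric measure spaces*, Geom. Funct. Anal. 9 (1999).

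[CK] J. Cheeger, B. Kleiner, *Inverse limit spaces satisfying a Poincaré inequality*, Anal. Geom. Metr. Spaces 3 (2015).

[CKS] J. Cheeger, B. Kleiner, A. Schioppa, *Infinitesimal structure of differentiability spaces, and metric differentiation*, Anal. Geom. Metr. Spaces 4 (2016), arXiv:1503.07348.

[D] G. C. David, *On the Lipschitz dimension of Cheeger–Kleiner*, arXiv:1908.04421.

[DMR] G. De Philippis, A. Marchese, F. Rindler, *On a conjecture of Cheeger*, in Measure Theory in Non-Smooth Spaces, De Gruyter, 2017.

[FHK] B. Franchi, P. Hajłasz, P. Koskela, *Definitions of Sobolev classes on metric spaces*, Ann. Inst. Fourier 49 (1999).

[HLW] S. Hoory, N. Linial, A. Wigderson, *Expander graphs and their applications*, Bull. Amer. Math. Soc. 43 (2006).

[K] S. Keith, *Modulus and the Poincaré inequality on metric measure spaces*, Math. Z. 245 (2003).

[KS] B. Kleiner, A. Schioppa, *PI spaces with analytic dimension 1 and arbitrary topological dimension*, arXiv:1504.06646.

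[La] T. Laakso, *Ahlfors Q-regular spaces with arbitrary Q > 1 admitting weak Poincaré inequality*, Geom. Funct. Anal. 10 (2000).

[LR] E. Le Donne, T. Rajala, *Assouad dimension, Nagata dimension, and uniformly close metric tangents*, arXiv:1306.5859.

[LS] U. Lang, T. Schlichenmaier, *Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions*, Int. Math. Res. Not. (2005).

[MMPZ] M. E. Mera, M. Morán, D. Preiss, L. Zajíček, *Porosity, σ-porosity and measures*, Nonlinearity 16 (2003).
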